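\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\bd}{{\bf d}}
\newcommand{\tD}{\widetilde D}
\numberwithin{equation}{section}

\title{Growth of Weil-Petersson volumes with arbitrarily many boundary components of arbitrary lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper concerns the Weil-Petersson volume $V_{g,n}(L)$ of the moduli space of hyperbolic surfaces of genus $g$ with $n$ geodesic boundary components of lengths $L=(L_1,\ldots,L_n)$. Mirzakhani \cite{M2} proved that for fixed $n$ the numbers $V_{g,n}=V_{g,n}(0)$ satisfy
\begin{equation}\label{mir}
\frac{V_{g,n+1}}{2gV_{g,n}}=4\pi^2+O(1/g),\qquad \frac{V_{g,n}}{V_{g-1,n+2}}=1+O(1/g).
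\end{equation}
We obtain the complete large genus expansion of $V_{g,n}(L)$, and of each of its coefficients, with {\em no restriction on $n$ or on $L$}. The relative error depends only on $g$ and is exponentially small. We then evaluate the leading term in closed form in two regimes, and extend (\ref{mir}) to arbitrary lengths.

\medskip\noindent
{\bf Notation.} The coefficient of $z^m$ in a Laurent series $f$ is $[z^m]f$. For polynomials or series, $f\preceq h$ means that $h-f$ has nonnegative coefficients, and $f\ll h$ means that $\pm f\preceq h$. The letter $C$ and the symbol $O$ stand for absolute constants unless we say otherwise.

\subsection{}
{\bf Volume polynomials and their approximations.} The volume is a polynomial in the $L_i^2$ \cite{M1}. With $|\bd|=d_1+\ldots+d_n$, write
\begin{equation}\label{br}
V_{g,n}(2L)=\sum_{|\bd|\le 3g-3+n}[\tau_{d_1}\cdots\tau_{d_n}]_{g,n}\prod_{i=1}^n\frac{L_i^{2d_i}}{(2d_i+1)!}.
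\end{equation}
Our approximations are built from the Bessel functions $J_1$ and $I_0$. Let
\begin{equation}\label{Z}
Z(x)=\frac{\sqrt{2x}}{2\pi}J_1(2\pi\sqrt{2x})-\sum_{i=1}^n s_i\,I_0(L_i\sqrt{2x}).
\end{equation}
Let $r$ be the power series in $s=(s_1,\ldots,s_n)$ with $r(0)=0$ and $Z(r)=0$, and put
\begin{equation}\label{A}
M_k=Z^{(k)}(r),\qquad
A(z)=2\sum_{k\ge1}\frac{M_k\,z^{2k+1}}{(2k+1)!!}=2\int_0^z Z\Big(r+\frac{z^2-v^2}{2}\Big)dv.
\end{equation}
At $s=0$ this function is
$$A_0(z)=\frac{\sin 2\pi z-2\pi z\cos 2\pi z}{4\pi^3}.$$
For $0\le k\le g-1$ define the polynomial
\begin{equation}\label{Vk}
V^{(k)}_{g,n}(L)=\frac{(2g-3-k)!}{4\pi}\;\frac{\partial^n}{\partial s_1\cdots\partial s_n}\Big|_{s=0}\;[z^0]\,\frac{\phi_k(z)}{A(z)^{2g-2-k}}.
\end{equation}
The $\phi_k$ are polynomials in $1/z,1/M_1,M_2,M_3,\ldots$ which do not depend on $g$ or $n$. They are defined in (\ref{phi}), and the first two are
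$$\phi_0=1,\qquad \phi_1=-\frac{17}{12M_1z^3}+\frac{M_2}{12M_1^2z}.$$

\subsection{}
{\bf New results.}

\medskip\noindent
{\bf I): Uniform asymptotics.} In \S\ref{Asym} we prove:

\begin{theo}\label{main}
There is an absolute constant $C$ such that for all $g\ge2$ and all $n\ge0$ the following hold between polynomials in $L$:
\begin{itemize}
\item[{\bf a)}] $\displaystyle V_{g,n}-V^{(0)}_{g,n}\ll \frac Cg\,V^{(0)}_{g,n}$;
\item[{\bf b)}] $\displaystyle V^{(k)}_{g,n}\ll C\,\frac{(k+1)!\,(2g-3-k)!}{(2g-3)!}\,V^{(0)}_{g,n}$ \ for $0\le k\le g-1$;
\item[{\bf c)}] $\displaystyle V_{g,n}-\sum_{k=0}^{g-1}V^{(k)}_{g,n}\ll C\Big(\frac45\Big)^g\,V^{(0)}_{g,n}$.
\end{itemize}
\end{theo}

In particular,
$$\sup_{n\ge0}\ \sup_{L\in[0,\infty)^n}\left|\frac{V_{g,n}(L)}{V^{(0)}_{g,n}(L)}-1\right|=O(1/g),$$
and keeping the terms with $k<K$ gives relative error $O_K(g^{-K})$ with the same uniformity. The order $1/g$ in (a) is sharp, by (\ref{top}).

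\medskip\noindent
{\bf II): Closed formulas.} Put $\chi=2g-2+n$ and
$$\Phi(z)=A_0(z)^{-\chi}\prod_{i=1}^n\frac{2\sinh(L_iz)}{L_i},$$
where a factor with $L_i=0$ equals $2z$. Let $\zeta$ be the point where $\Phi$ is smallest on $(0,1/2]$, and let $\sigma^2=\frac14(z\partial_z)^2\log\Phi\,(\zeta)$. In \S\ref{Closed} we deduce:

\begin{theo}\label{closed}
Let $g\ge2$ and $n\ge0$.
\begin{itemize}
\item[{\bf a)}] If $n_0$ of the integers $d_1,\ldots,d_n$ are zero, then
$$[\tau_{d_1}\cdots\tau_{d_n}]_{g,n}=\Big(1+O\Big(\frac{1+n_0^2}{g}\Big)\Big)\,\frac{\Gamma(\chi)}{4\pi}\,[z^0]\frac{(2z)^{2|\bd|+n}}{A_0(z)^{\chi}}.$$
\item[{\bf b)}] For all $L\in[0,\infty)^n$,
$$V_{g,n}(L)=\Big(1+O\Big(\frac{1+n^2}{g}\Big)\Big)\,\frac{\Gamma(\chi)\,\Phi(\zeta)}{4\pi\sqrt{2\pi}\,\sigma}.$$
\item[{\bf c)}] For fixed $n$ and $g\to\infty$, uniformly in $L\in[0,\infty)^n$,
$$\frac{V_{g,n+1}(L,0)}{2g\,V_{g,n}(L)}=\frac{2\zeta}{A_0(\zeta)}\big(1+O_n(1/g)\big),\qquad
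\frac{V_{g,n}(L)}{V_{g-1,n+2}(L,0,0)}=\frac{1+O_n(1/g)}{4\zeta^2}.$$
\end{itemize}
\end{theo}

For $L=0$ we have $\zeta=1/2+O_n(1/g)$. Since $A_0(1/2)=1/4\pi^2$, part (c) then reduces to (\ref{mir}). Theorem \ref{equal} gives a closed formula when $n$ is proportional to $g$ and all the boundary components have the same length.

\subsection{}
Our main tool is a change of variables. The genus $g$ generating function of intersection numbers is a polynomial $F_g$ in the variables $u,p_1,p_2,\ldots$ defined by $1/A=uz^{-3}\exp(\sum p_jz^{2j})$. In these variables, adding a boundary component is a derivation with nonnegative coefficients, and the Weil-Petersson point has positive coordinates. A coefficientwise estimate for $F_g$ therefore passes to every $n$ and $L$ without loss. In the same variables the Virasoro constraints say that, up to small errors, each normalized coefficient of $F_g$ is an average of other ones in genus $g$ and $g-1$. We show that this averaging is a contraction.

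\subsection{}
{\bf Notes and remarks.}
\begin{itemize}
\item Mirzakhani and Zograf \cite{MZ} expanded $V_{g,n}$ in powers of $1/g$ for fixed $n$, up to a universal constant. Zograf's conjectured value $1/\sqrt\pi$ of that constant was proved by Wang, Li, Qiu, Wang, Zhong, Chen and Xia \cite{W+} and by Liu and Xu \cite{LX}. Both proofs use Painlev\'e I. Theorem \ref{closed}(b) recovers the value from Stirling's formula.

\item The closest earlier work is \cite{W+}. It gives an expansion of the cusp volumes $V_{g,n}$ which is uniform in $n$, with a closed leading term and error $O(e^{-ag})$ for some $a>0$. The leading term is extended there to a bounded number of boundary components of bounded length. That paper also finds the ratios of consecutive coefficients of $V_{g,1}(L)$ with error $O(g^{-1/8})$. Theorem \ref{main} removes both restrictions on the boundary, to all orders, and Theorem \ref{closed}(a) gives every coefficient of $V_{g,1}(L)$ with error $O(1/g)$. Positivity of a recursion kernel along a one-parameter deformation is central to both \cite{W+} and \cite{LX}. We do not use their results.

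\item For fixed $n$, the dependence on $L$ was studied in \cite{MP} and \cite{AM}, and by Guillermit \cite{Gu} for lengths $O(\sqrt g)$. In that range Theorem \ref{closed}(b) gives a Gaussian factor $\exp(-(\sum L_i)^2/16\pi^2g)$. The factor stated in \cite{Gu} has $32$ in place of $16$. Our constant agrees with the term $-k^2/\pi^2g$ in the expansion of $[\tau_k\tau_0^{n-1}]_{g,n}/V_{g,n}$ in \cite{MZ} and \cite{LX}.

\item The coefficients of top degree are pure $\psi$ intersection numbers. Their asymptotics were found by Aggarwal \cite{Ag} for $n=o(\sqrt g)$, and by Guo, Yang and Zagier \cite{GYZ} uniformly in $n$. The idea of reading the Virasoro constraints as a random walk comes from \cite{Ag}.

\item For $n\le1$, a contour integral for the leading term was predicted from a matrix model by Saad, Shenker and Stanford \cite{SSS}. The terms (\ref{Vk}) are a coefficientwise form of the one-instanton corrections, which were derived in \cite{EGGLS} under a resurgence hypothesis. For the function (\ref{Z}), see \cite{BZ}.
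\end{itemize}

\noindent
{\bf Questions.}
\begin{itemize}
\item We do not claim that $4/5$ is optimal. Outside Lemma \ref{contr}, our errors are at most a power of $g$ times $4^{-g}$. Can $4/5$ be replaced by any number greater than $1/4$?
\item Outside the ranges of Theorems \ref{closed} and \ref{equal}, we leave the leading term in the form (\ref{Vk}). Is there one saddle point formula for it, valid for all $n$ and $L$?
\end{itemize}

\section{Background and notation}\label{BN}

This section collects the known facts used in the proofs.

\subsection{}
{\bf Generating functions.} Let $\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g=\int_{\overline{\mathcal M}_{g,n}}\psi_1^{d_1}\cdots\psi_n^{d_n}$. This number is zero unless $|\bd|=3g-3+n$ and $2g-2+n>0$. Put
$$\cF_g(t)=\sum_{n,\bd}\frac{1}{n!}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\,t_{d_1}\cdots t_{d_n},\qquad \cF=\sum_{g\ge0}\hbar^{2g-2}\cF_g,$$
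$$q_d=\frac{t_d-\delta_{d,1}}{(2d+1)!!},\qquad \partial_d=\frac{\partial}{\partial q_d},\qquad W_g(\bd)=\partial_{d_1}\cdots\partial_{d_n}\cF_g\big|_{t_0=0}.$$
For general $t$, let $Z(x)=x-\sum_{d\ge0}t_dx^d/d!$, and let $r(t)$ be the root of $Z$ which vanishes at $t_0=0$. Define $M_k$ and $A$ by (\ref{A}). Then $\partial_0r=1/M_1$ and $\partial_0M_k=M_{k+1}/M_1$ for $k\ge1$. On $t_0=0$ we have
\begin{equation}\label{A0}
M_k=\delta_{k,1}-t_k,\qquad A(z)=-2\sum_{d\ge1}q_dz^{2d+1}.
\end{equation}

\subsection{}
{\bf Formulas for the intersection numbers.}

\medskip\noindent
{\bf I.} We have $\sum_{d\ge1}(2d+1)q_d\,\partial_{d-1}\cF+t_0^2/2\hbar^2=0$, and for $j\ge1$
$$\sum_{d\ge0}(2d+1)q_d\,\partial_{d+j}\cF+\frac{\hbar^2}{2}\sum_{a+b=j-1}\big(\partial_a\partial_b\cF+\partial_a\cF\,\partial_b\cF\big)=0.$$

\noindent
{\bf II.} We have $\partial_0^2\cF_0=r$ and $\cF_1=-\frac1{24}\log M_1$. For $g\ge2$,
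$$\cF_g=M_1^{2-2g}\sum_{\sum(k-1)l_k=3g-3}\langle\tau_2^{l_2}\tau_3^{l_3}\cdots\rangle_g\prod_{k\ge2}\frac{(-M_k/M_1)^{l_k}}{l_k!}.$$
Moreover $\langle\tau_{3g-2}\rangle_g=1/(24^gg!)$.

\medskip\noindent
{\bf III.} Let $t_0^*=t_1^*=0$ and $t_k^*=-(-2\pi^2)^{k-1}/(k-1)!$ for $k\ge2$. For $g\ge2$,
$$[\tau_{d_1}\cdots\tau_{d_n}]_{g,n}=4^{|\bd|}\,W_g(\bd)(t^*).$$

\noindent
{\bf References.} The formulas in ({\bf I}) are the string equation and the Virasoro form of the Witten-Kontsevich theorem \cite{Wi}, \cite{Ko}, \cite{DVV}. For ({\bf II}) see \cite{IZ}. Formula ({\bf III}) combines the identity $V_{g,n}(L)=\int\exp(2\pi^2\kappa_1+\frac12\sum L_i^2\psi_i)$ of \cite{M1} with the description of $\kappa_1$ as a shift of the variables $t_k$ \cite{KMZ}, \cite{MaZ}.

\medskip\noindent
{\bf Remark.} The substitution
\begin{equation}\label{ts}
t_d=t_d^*+\sum_{i=1}^n s_i\frac{L_i^{2d}}{2^d\,d!}
\end{equation}
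turns $Z$ into the function (\ref{Z}), and gives $\partial/\partial s_i=\sum_d\frac{L_i^{2d}}{(2d+1)!}\,\partial_d$.

\section{Asymptotic behavior of the volume polynomials}\label{Asym}

Throughout this section $A$ and $M_k$ are the functions of $t_1,t_2,\ldots$ in (\ref{A0}).

\subsection{}
{\bf Positive coordinates.} Define $u,p_1,p_2,\ldots$ by
$$\frac1{A(z)}=\frac{u}{z^3}\,e^{P(z)},\qquad P(z)=\sum_{j\ge1}p_jz^{2j}.$$
Then $u=3/(2M_1)$. If $p_j$ has weight $j$, then $M_k/M_1$ is a homogeneous polynomial in the $p_j$ of weight $k-1$. The change of variables is triangular, so $\cR=\mathbb R[u,p_1,p_2,\ldots]$ is a polynomial ring. On $\cR$ and $\cR((z))$, the relations $\preceq$ and $\ll$ refer to the monomials in $u$, $p_j$ and $z$.

Define derivations by $D_d=\partial_d$ for $d\ge1$, and by $D_0M_k=M_{k+1}/M_1$. By (\ref{A}) and (\ref{A0}),
\begin{equation}\label{DA}
D_dA=-2z^{2d+1}\quad(d\ge1),\qquad D_0A=\frac{2u}{3z}A'-2z.
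\end{equation}
Write $D_\bd$ for the product of the $D_{d_i}$, {\em with all factors $D_0$ applied first}.

Each $f\in\cR$ is a polynomial in $1/M_1,M_2,\ldots$. Substituting the full series $M_k(t)$ extends it to a function $\hat f$ of all the $t_d$. We have $\partial_0\hat f=\widehat{D_0f}$, and for $d\ge1$ the derivative $\partial_d$ commutes with restriction to $t_0=0$. Hence
$$\partial_{d_1}\cdots\partial_{d_n}\hat f\,\big|_{t_0=0}=D_\bd f.$$
For $g\ge2$, ({\bf II}) shows that $F_g=\cF_g|_{t_0=0}$ lies in $\cR$, and that $W_g(\bd)=D_\bd F_g$. Put
$$\cV_nf=\sum_{\bd}(D_\bd f)(t^*)\prod_{i=1}^n\frac{L_i^{2d_i}}{(2d_i+1)!}.$$
This equals $\partial_{s_1}\cdots\partial_{s_n}\hat f|_{s=0}$ under the substitution (\ref{ts}). By ({\bf III}), $\cV_nF_g=V_{g,n}(L)$.

\begin{lemm}\label{pos}
Each $D_d$ maps $\cR$ to itself and preserves $\preceq$. If $f\ll h$ in $\cR$, then $\cV_nf\ll\cV_nh$ for every $n\ge0$.
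\end{lemm}
\noindent{\bf Proof.} By (\ref{DA}),
$$D_d(\log u+P)=2u\,z^{2d-2}e^P\quad(d\ge1),\qquad D_0(\log u+P)=2u\,\frac{e^P-1}{z^2}+\frac{2u}{3}\,\frac{P'}{z}.$$
So $D_du$ and $D_dp_j$ are polynomials with nonnegative coefficients. This proves the first claim.

At $t^*$ we have $A=A_0$, which is a constant multiple of $z^{3/2}J_{3/2}(2\pi z)$. The product formula for $J_{3/2}$, whose zeros are real, gives
\begin{equation}\label{prod}
A_0(z)=\frac23z^3\prod_{i\ge1}\Big(1-\frac{z^2}{\rho_i^2}\Big),\qquad \frac12<\rho_1<\rho_2<\cdots.
\end{equation}
Here $\rho_1>1/2$ because $A_0'(z)=z\sin(2\pi z)/\pi$. Thus $u=3/2$ and $p_j=\frac1j\sum_i\rho_i^{-2j}>0$ at $t^*$. The second claim follows. \hfill$\Box$

\subsection{}
{\bf Basic estimates.} For integers $k\ge1$ and $c\ge0$, put
$$G(k,c)=\Gamma(k)\,[z^{-c}]A^{-k}\succeq0.$$
We abbreviate $G_g=G(2g-2,0)$ and $G_g(\bd)=2^nG(2g-2+n,\,2|\bd|+n)$. Since $A^{-k}A^{-k'}=A^{-k-k'}$,
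\begin{equation}\label{conv}
\sum_{c+c'=m}G(k,c)\,G(k',c')\preceq\frac{\Gamma(k)\Gamma(k')}{\Gamma(k+k')}\,G(k+k',m).
\end{equation}

\begin{lemm}\label{basic}
\begin{enumerate}
\item For $d\ge1$ we have $D_dG(k,c)=2G(k+1,c+2d+1)$. Also
$$1-\frac{c}{3k}\ \le\ \frac{D_0G(k,c)}{2G(k+1,c+1)}\ \le\ 1+\frac{\max(2-c,0)}{3k},$$
in the sense of $\preceq$ after clearing the denominator.
\item Let $g\ge2$, and let $\bd$ have $n_0$ zero entries. Then
$$\Big(1-\frac{n_0^2}{6g}\Big)G_g(\bd)\preceq D_\bd G_g\preceq\Big(1+\frac2g\Big)G_g(\bd).$$
If $n_0=0$, then $D_\bd G_g=G_g(\bd)$.
\item If $h\in\{0,1\}$ and $2h-2+n>0$, then $W_h(\bd)\ll G_h(\bd)$. Moreover $W_0(\bd)=0$ for $n\le2$.
\end{enumerate}
\end{lemm}
\noindent{\bf Proof.} The first formula is immediate from (\ref{DA}), which also gives
$$D_0G(k,c)=2G(k+1,c+1)+\tfrac23(2-c)\,\Gamma(k)\,[z^{-c-1}]\,uz^{-3}A^{-k}.$$
Since $0\preceq uz^{-3}A^{-k}\preceq A^{-k-1}$, this proves (1).

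For (2), apply (1) with $(k,c)=(2g-2+i,i)$ for $0\le i<n_0$, and then apply the remaining derivations. Lemma \ref{pos} allows us to multiply the bounds. The lower factors are positive and at least $1-i/3g$. Only the first two upper factors exceed $1$, and their product is at most $1+2/g$.

For dimension reasons, $W_0(\bd)=0$ unless three of the $d_i$ vanish. By ({\bf II}),
$$W_0(0,0,0)=\tfrac23G(1,3),\qquad W_1(0)=\tfrac5{36}G(1,1),\qquad W_1(1)=\tfrac1{12}G(1,3),$$
and $W_1(d)=0$ for $d\ge2$. All other $W_0(\bd)$ and $W_1(\bd)$ are obtained from these by the derivations $D_d$. So (3) follows from (1). \hfill$\Box$

\medskip
For $g\ge2$, let $\cR_g$ be the span of the monomials $u^{2g-2}p_{\lambda_1}\cdots p_{\lambda_m}$, where $\lambda$ runs over the partitions of $3g-3$. Both $F_g$ and $G_g$ lie in $\cR_g$. For $f\in\cR_g$, let $f[\lambda]$ be the coefficient of this monomial in $f$ divided by its coefficient in $G_g$. Explicitly,
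\begin{equation}\label{norm}
f[\lambda]=\frac{\partial_{p_{\lambda_1}}\cdots\partial_{p_{\lambda_m}}f}{\Gamma(2g-2)\,u^{2g-2}\,(2g-2)^m}.
\end{equation}
Put $\|f\|=\max_\lambda|f[\lambda]|$, and set $\|F_1\|=1$ by convention. Then $f\ll\|f\|G_g$, so Lemmas \ref{pos} and \ref{basic} give
\begin{equation}\label{Df}
D_\bd f\ll2\|f\|\,G_g(\bd).
\end{equation}
Together with (\ref{conv}), this shows that for $1\le h\le g-2$ and $f\in\cR_{g-h}$,
\begin{equation}\label{split}
\sum_{a+b=j-1}W_h(a)\,D_bf\ll\frac{16\,\|F_h\|\,\|f\|}{(2g-3)\binom{2g-4}{2h-2}}\;G(2g-2,2j).
\end{equation}
We will also use the elementary bound
\begin{equation}\label{binom}
\binom{2g-4}{2h-2}\ge(g/h)^{2h-2}\ge4^{h-1}\qquad(1\le h\le g/2).
\end{equation}

\subsection{}
{\bf The Virasoro constraints as a contraction.} For $j\ge1$, the vector field $\Lambda_j=-\sum_{d\ge1}(2d+1)q_d\partial_{d+j}$ satisfies $\Lambda_jA=-z^{2j+1}A'$. It therefore sends $\log u+P$ to $3z^{2j}-z^{2j+1}P'$. That is,
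$$\Lambda_j=3\,\partial_{p_j}-\sum_{i\ge1}2i\,p_i\,\partial_{p_{i+j}}.$$
For $g\ge3$, the restriction of ({\bf I}) to $t_0=0$ reads
\begin{equation}\label{vir}
\Lambda_jF_g-\frac12\sum_{a+b=j-1}D_{(a,b)}F_{g-1}=\frac12\sum_{a+b=j-1}\ \sum_{h=1}^{g-1}W_h(a)\,W_{g-h}(b).
\end{equation}

For $f\in\cR_g$, let $e(f)$ be the value of $f[\lambda]$ at the partition with one part. Let $\omega_m(f)$ be the difference between the largest and the smallest value of $f[\lambda]$ over the partitions with at most $m$ parts. Put $\alpha(f)=\max_{m\ge1}\omega_m(f)/m$. Then
\begin{equation}\label{osc}
\|f-e(f)G_g\|\le3g\,\alpha(f).
\end{equation}
The next lemma is the main step.

\begin{lemm}\label{contr}
Let $g\ge3$, $f\in\cR_g$ and $f'\in\cR_{g-1}$. Suppose that
$$\Lambda_jf-\frac12\sum_{a+b=j-1}D_{(a,b)}f'\ll\delta\,G(2g-2,2j)\qquad(1\le j\le3g-3).$$
Then, with $\epsilon=C(\delta/g+\|f'\|/g^2)$,
$$\alpha(f)\le\tfrac79\,\alpha(f')+2\epsilon,\qquad|e(f)-e(f')|\le2\alpha(f')+\epsilon.$$
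\end{lemm}
\noindent{\bf Proof.} Put $N=3g-3$. Let $\lambda$ be a partition of $N$ with $m$ parts. Let $j$ be its smallest part, and let $\mu_1,\ldots,\mu_{m-1}$ be the other parts. Apply $\partial_{p_{\mu_1}}\cdots\partial_{p_{\mu_{m-1}}}$ to the hypothesis, and divide by $\Gamma(2g-2)u^{2g-2}(2g-2)^{m-1}$. The terms transform as follows.
\begin{itemize}
\item $G(2g-2,2j)$ becomes $1$.
\item $\Lambda_jf$ becomes $2Nf[\lambda]-\sum_i2\mu_if[\mu^i]$, where $\mu^i$ is $\mu$ with $\mu_i$ replaced by $\mu_i+j$.
\item $D_{(a,b)}f'$ becomes $4\sum_\nu\pi_{ab}(\nu)f'[\nu]$, with weights $\pi_{ab}(\nu)$ that do not depend on $f'$.
\end{itemize}
The weights are nonnegative by Lemma \ref{pos}. A derivation lowers the degree in the $p_i$ by at most one, so they vanish unless $\nu$ has at most $m+1$ parts. To find their sum, take $f'=G_{g-1}$ and note that $G_{g-1}(a,b)=4G(2g-2,2j)$. By Lemma \ref{basic}(2), the sum is exactly $1$ if $a,b\ge1$. For the other pairs $(a,b)$, of which there are at most two, it is positive and equal to $1+O(1/g)$. There are $j$ pairs in all. Dividing by $2N$, we get
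\begin{equation}\label{avg}
\Big|f[\lambda]-\sum_{i=1}^{m-1}\frac{\mu_i}{N}f[\mu^i]-\frac jN\,\xi\Big|\le\epsilon,
\end{equation}
where $\xi$ is a convex combination of values of $f'$ on partitions with at most $m+1$ parts. Note that $\sum\mu_i/N+j/N=1$ and $j/N\le1/m$.

For $m=1$, (\ref{avg}) says that $|e(f)-\xi|\le\epsilon$. Since $|\xi-e(f')|\le\omega_2(f')$, this gives the second inequality of the lemma.

Let $U_k$ be the maximum of $f'$ on partitions with at most $k$ parts, and put $y_k=U_{k+1}+\epsilon-e(f)$. These numbers are nondecreasing, and they are nonnegative by the case $m=1$. Put $\bar y_m=\frac1m\sum_{k=2}^my_k$. Then $\bar y_{m-1}\le y_m$ and
$$\bar y_m=\Big(1-\frac1m\Big)\bar y_{m-1}+\frac1m\,y_m\ge\bar y_{m-1}.$$
We claim that
$$f[\lambda]-e(f)\le\bar y_m+(m-1)\epsilon$$
whenever $\lambda$ has at most $m$ parts. This is trivial for $m=1$. In the inductive step we may assume that $\lambda$ has exactly $m$ parts. Each $\mu^i$ has $m-1$ parts, so (\ref{avg}) and $j/N\le1/m$ give
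$$f[\lambda]-e(f)\le\Big(1-\frac jN\Big)\bar y_{m-1}+\frac jN\,y_m+(m-1)\epsilon\le\bar y_m+(m-1)\epsilon.$$
Now add the claim to the corresponding one for $-f$ and $-f'$:
$$\omega_m(f)\le\frac1m\sum_{k=2}^m\omega_{k+1}(f')+2m\epsilon\le\frac{(m-1)(m+4)}{2m}\,\alpha(f')+2m\epsilon.$$
The maximum of $(m-1)(m+4)/2m^2$ over positive integers is $7/9$, attained at $m=3$. \hfill$\Box$

\subsection{}
{\bf The leading term.} At $p=0$ and $u=3/2$ we have $\partial_{p_j}=\frac13\partial_{j+1}$. So ({\bf II}) and Stirling's formula give
\begin{equation}\label{top}
e(F_g)=\frac{(6g-3)!!}{3\cdot24^g\,g!\,(3/2)^{2g-2}\,(2g-2)!}=\frac1{4\pi}\Big(1-\frac{17}{36g}+O(g^{-2})\Big).
\end{equation}
The number $4\pi e(F_g)$ is the ratio of the top coefficients of $V_{g,1}(L)$ and $V^{(0)}_{g,1}(L)$.

\begin{prop}\label{lead}
We have $\|F_g-G_g/4\pi\|=O(1/g)$.
\end{prop}
\noindent{\bf Proof.} By (\ref{vir}), (\ref{split}) and (\ref{binom}), Lemma \ref{contr} applies to $F_g$ and $F_{g-1}$ with
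\begin{equation}\label{eps}
\epsilon\le\frac{C}{g^2}\sum_{1\le h\le g/2}(h/g)^{2h-2}\,\|F_h\|\,\|F_{g-h}\|.
\end{equation}
We first show that $\|F_g\|$ is bounded. Put $\beta_1=1$ and $\beta_g=1+g\,\alpha(F_g)$. By (\ref{osc}) and (\ref{top}), $\|F_g\|\le C\beta_g$. So for large $g$,
\begin{equation}\label{beta}
\beta_g\le1+\frac45\beta_{g-1}+\frac Cg\sum_{1\le h\le g/2}(h/g)^{2h-2}\beta_h\beta_{g-h}.
\end{equation}
Choose $g_0$ so that for $g\ge g_0$ this holds and $\frac Cg\sum_{h\ge1}4^{1-h}\le\frac12$. Choose $R\ge4$ with $\beta_g\le R^g$ for $g<g_0$. By induction, $\beta_g\le R^g$ for all $g$.

Let $\eta=(2R)^{-1/2}$ and $\beta_g^*=\max_{h\le g}\beta_h$. For $h\le\eta g$ we have $(h/g)^{2h-2}\beta_h\le2^{1-h}R$. For the other $h$ in (\ref{beta}) we have $(h/g)^{2h-2}\le4^{1-\eta g}$. Hence, for large $g$,
$$\beta_g\le1+\frac9{10}\beta_g^*+C\,4^{-\eta g}\max_{1\le h\le g/2}\beta_h\beta_{g-h}.$$
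Suppose that $\beta_g=O(\rho^g)$ with $\rho\ge1$, and let $\tilde\rho=\max(1,4^{-\eta}\rho)$. The last inequality gives $\beta_g^*\le\frac9{10}\beta_g^*+O(\tilde\rho^{\,g})$, so $\beta_g=O(\tilde\rho^{\,g})$. Starting from $\rho=R$, we reach $\rho=1$ in finitely many steps.

Thus $\|F_g\|$ is bounded, and (\ref{eps}) becomes $\epsilon=O(g^{-2})$. Lemma \ref{contr} now gives $\alpha(F_g)=O(g^{-2})$. We conclude by (\ref{osc}) and (\ref{top}). \hfill$\Box$

\medskip
By (\ref{Df}) and Lemma \ref{basic}(3), it follows that
\begin{equation}\label{allW}
W_h(\bd)\ll C\,G_h(\bd)\qquad\text{whenever }2h-2+n>0.
\end{equation}

\subsection{}
{\bf The correction terms.} Consider the shift
\begin{equation}\label{shift}
q_d\ \mapsto\ q_d-\frac{2\hbar}{(2d+1)z^{2d+1}}\qquad(d\ge0).
\end{equation}
Let $\cF+Q$ be the image of $\cF$ under this shift, defined by Taylor's formula. Since $W_0(\bd)=0$ for $n\le2$, on $t_0=0$ we have $Q=\sum_{k\ge1}\hbar^kQ_k$ and $\hbar\,\partial_bQ=\sum_{k\ge1}\hbar^kQ_k^b$. Here
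$$Q_k=\sum_{\substack{n\ge1,\ h\ge0\\2h-2+n=k}}\frac{(-2)^n}{n!}\sum_{d_1,\ldots,d_n}W_h(\bd)\prod_{i=1}^n\frac{z^{-2d_i-1}}{2d_i+1}.$$
The formula for $Q_k^b$ is the same, with $W_h(b,\bd)$ in place of $W_h(\bd)$ and with $2h-1+n=k$. Define
\begin{equation}\label{phi}
\sum_{k\ge0}\hbar^k\phi_k=\exp\sum_{k\ge1}\hbar^kQ_k,\qquad F_g^{(k)}=\frac{\Gamma(2g-2-k)}{4\pi}\,[z^0]\,\phi_kA^{k+2-2g}.
\end{equation}
Then $V_{g,n}^{(k)}=\cV_nF_g^{(k)}$, and $F_g^{(0)}=G_g/4\pi$.

Put $S=Q+\frac2\hbar\sum_{d\ge0}q_dz^{2d+1}$ and $\Psi=e^S$. We treat $\Psi$ as a symbol which is differentiated by the chain rule. On $t_0=0$,
$$\Psi=e^{-A/\hbar}\sum_{k\ge0}\hbar^k\phi_k,\qquad\hbar\,\partial_b\Psi=e^{-A/\hbar}\sum_{k\ge0}\hbar^k\phi_k^b,$$
where $\phi_k^b=2z^{2b+1}\phi_k+\sum_{i=1}^kQ_i^b\,\phi_{k-i}$.

\begin{lemm}\label{gev}
We have $\phi_k\ll C(k+1)!\,A^{-k}$ and $\phi_k^b\ll C(k+1)!\,z^{2b+1}A^{-k}$. Consequently, for $k\le g-1$ we have $F_g^{(k)}\in\cR_g$ and
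\begin{equation}\label{Fk}
\|F_g^{(k)}\|\le C\,\frac{(k+1)!\,(2g-3-k)!}{(2g-3)!}.
\end{equation}
\end{lemm}
\noindent{\bf Proof.} Let $2h-2+n=k$. By (\ref{allW}), $W_h(\bd)\,z^{-2|\bd|-n}\ll C2^n\Gamma(k)A^{-k}$, and $W_h(\bd)=0$ unless $2|\bd|+n\le3k$. Therefore
$$Q_k\ll C\,\Gamma(k)\exp\Big(\sum_{2d+1\le3k}\frac4{2d+1}\Big)A^{-k}.$$
The exponential is $O(k^2)$, so $Q_k\ll C(k+1)!\,A^{-k}$. In the same way, $Q_k^b\ll C(k+1)!\,z^{2b+1}A^{-k}$. Now
$$\sum_{i=0}^k(i+1)!\,(k-i+1)!\le C\,(k+1)!.$$
So the coefficient of $\hbar^k$ in $Q^m/m!$ is $\ll\frac{C^m}{m!}(k+1)!\,A^{-k}$. Summing over $m$ bounds $\phi_k$, and one more convolution bounds $\phi_k^b$. Finally, $\phi_kA^{k+2-2g}\ll C(k+1)!\,A^{2-2g}$ gives the last assertion. \hfill$\Box$

\medskip
The next lemma expresses the classical commutation relation between the Virasoro operators and the KdV vertex operator (compare \cite{ASM}). We include the computation. Put $\tD_d=D_d$ for $d\ge1$, and
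$$\tD_0\Theta=D_0\Theta-\frac{2u}{3}\,z\partial_z(z^{-2}\Theta).$$
Let $\tD_{(a,b)}=\tD_{\max(a,b)}\tD_{\min(a,b)}$.

\begin{lemm}\label{vertex}
On $t_0=0$ we have $\partial_b\Psi=\tD_b\Psi$, and for $j\ge1$
\begin{equation}\label{lin}
\Lambda_j\Psi+z\partial_z(z^{2j}\Psi)=\sum_{a+b=j-1}\Big(\frac12\tD_{(a,b)}(\hbar^2\Psi)+\sum_{h\ge1}W_h(a)\,\tD_b(\hbar^{2h}\Psi)\Big).
\end{equation}
\end{lemm}
\noindent{\bf Proof.} By the chain rule, $z\partial_zQ=2\hbar\sum_dz^{-2d-1}\partial_d(\cF+Q)$. Apply the shift (\ref{shift}) to the $j$-th equation in ({\bf I}), and subtract the unshifted equation. This gives
\begin{multline*}
\sum_{d\ge0}(2d+1)q_d\partial_{d+j}Q+\frac{\hbar^2}2\sum_{a+b=j-1}\big(\partial_a\partial_bQ+\partial_aQ\,\partial_bQ+2\partial_a\cF\,\partial_bQ\big)\\
=z^{2j+1}\partial_zQ-2\hbar\sum_{a+b=j-1}z^{2b+1}\partial_a(\cF+Q).
\end{multline*}
Since $\partial_bS=\partial_bQ+2z^{2b+1}/\hbar$, the left side with $S$ in place of $Q$ equals $z^{2j+1}\partial_zS+2jz^{2j}$. In terms of $\Psi$,
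\begin{equation}\label{lin0}
\sum_{d\ge0}(2d+1)q_d\partial_{d+j}\Psi+\frac{\hbar^2}2\sum_{a+b=j-1}\big(\partial_a\partial_b\Psi+2\partial_a\cF\,\partial_b\Psi\big)=z\partial_z(z^{2j}\Psi).
\end{equation}

Regard $D_0$ and $u$ as independent of $t_0$. The vector field in the string equation is then $Y=(1-t_1)(D_0-\partial_0)$. The same subtraction gives
$$YQ=z^{-1}\partial_zQ+\frac{2t_0}{\hbar z}-\frac2{z^2},\qquad\text{so}\qquad YS=z^{-1}\partial_zS-\frac2{z^2}.$$
Thus $Y\Psi=z\partial_z(z^{-2}\Psi)$, which says that $\partial_0\Psi=\tD_0\Psi$. As $\partial_0$ commutes with $\tD_0$, we get $\partial_a\partial_b\Psi=\tD_{(a,b)}\Psi$ for all $a,b$. Now put $t_0=0$ in (\ref{lin0}). \hfill$\Box$

\subsection{}
{\bf The remainder.} Put $H_g=\sum_{k=0}^{g-1}F_g^{(k)}$ and $E_g=F_g-H_g$. Given $g$ and $j$, call an element of $\cR$ {\em negligible} if it is $\ll Cg^C4^{-g}\,G(2g-2,2j)$.

\begin{lemm}\label{approx}
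For $g\ge4$ and $1\le j\le3g-3$, the following element is negligible:
$$\Lambda_jE_g-\sum_{a+b=j-1}\Big(\frac12D_{(a,b)}E_{g-1}+\sum_{1\le h<g/2}W_h(a)\,D_bE_{g-h}\Big).$$
\end{lemm}
\noindent{\bf Proof.} With $F$ in place of $E$, this expression is the term $h=g/2$ of (\ref{vir}), or zero if $g$ is odd. That term is negligible by (\ref{split}). It remains to treat $H$ in place of $E$.

Let $\Theta=e^{-A/\hbar}\sum_k\hbar^k\theta_k$, where the sum is a Laurent series in $\hbar$ and $\theta_k\in\cR[u^{-1}]((z))$. Define the $\cR$-linear maps
$$T\Theta=\sum_{k\le g-1}\Gamma(2g-2-k)\,[z^0]\,\theta_kA^{k+2-2g},\qquad B\Theta=\Gamma(g-1)\,[z^0]\,\theta_gA^{1-g}.$$
Then $T\Psi=4\pi H_g$, and more generally
\begin{equation}\label{Th}
T(\hbar^{2h}\Psi)=4\pi\sum_{0\le k\le g-1-2h}F^{(k)}_{g-h}.
\end{equation}
If $D$ is a derivation of $\cR$, the coefficients of $D\Theta$ are $D\theta_k-\theta_{k+1}DA$. The same holds for $z\partial_z$, and $[z^0]\,z\partial_z=0$. Comparing term by term, we find
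$$T(D\Theta)=D\,T\Theta-B\big((DA)\Theta\big),\qquad T(z\partial_z\Theta)=-B(zA'\Theta).$$
Since $\Lambda_jA=-z^{2j+1}A'$, the map $T$ sends the left side of (\ref{lin}) exactly to $4\pi\Lambda_jH_g$. For the right side, (\ref{DA}) gives
\begin{equation}\label{TD}
T(\tD_b\Theta)=D_b\,T\Theta+2B(z^{2b+1}\Theta)\qquad(b\ge0).
\end{equation}
Applying this twice, for $a\ge b$, gives
\begin{equation}\label{TDD}
T(\tD_a\tD_b\,\hbar^2\Psi)=D_aD_b\,T(\hbar^2\Psi)+2D_aB(z^{2b+1}\hbar^2\Psi)+2B(z^{2a+1}\hbar^2\tD_b\Psi).
\end{equation}

We check that all terms containing $B$ are negligible. The element $B(z^{2b+1}\hbar^{2h}\Psi)$ vanishes if $2h>g$. For $2\le2h\le g$ and $a+b=j-1$, Lemma \ref{gev} gives
\begin{align}
B(z^{2b+1}\hbar^{2h}\Psi)&\ll C\,\frac{(g-2)!\,(g-2h+1)!}{(2g-2h-2)!}\,G(2g-2h-1,2b+1),\label{B1}\\
B(z^{2a+1}\hbar^2\tD_b\Psi)&\ll C\,\frac{(g-2)!\,g!}{(2g-3)!}\,G(2g-2,2j).\label{B2}
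\end{align}
The last term of (\ref{TDD}) is negligible by (\ref{B2}). The middle term is negligible by (\ref{B1}) with $h=1$ and Lemma \ref{basic}(1). Next multiply (\ref{B1}) by $W_h(a)$ and sum over $a+b=j-1$. By (\ref{allW}) and (\ref{conv}), the result is majorized by $G(2g-2,2j)$ times
$$C\,\frac{(g-2)!\,(g-2h+1)!\,(2h-2)!}{(2g-3)!}\le C\,\frac{(g-2)!\,(g-1)!}{(2g-3)!}.$$
So it is negligible too.

Finally, for $1\le h<g/2$ we replace (\ref{Th}) by $4\pi H_{g-h}$. This adds the terms $F^{(k)}_{g-h}$ with $g-2h\le k\le g-h-1$. By (\ref{Df}), (\ref{split}) and (\ref{Fk}), the contribution of each is majorized by $G(2g-2,2j)$ times
$$Cg^C\,\frac{(2h-2)!\,(k+1)!\,(2g-2h-3-k)!}{(2g-3)!}.$$
The three integers in the numerator have sum $2g-4$, and each is at most $g-1$. By log-convexity, the product of their factorials is at most $(g-1)!\,(g-3)!$. So these terms are negligible. There are $O(g^2)$ negligible terms in all, and the lemma follows. \hfill$\Box$

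\begin{prop}\label{exp}
We have $\|E_g\|=O((4/5)^g)$.
\end{prop}
\noindent{\bf Proof.} By Proposition \ref{lead} and (\ref{Fk}), $\|E_g\|=O(1/g)$. By Lemma \ref{approx}, (\ref{split}) and (\ref{binom}), Lemma \ref{contr} applies to $E_g$ and $E_{g-1}$, for $g\ge4$, with
$$\epsilon=\epsilon_g\le\frac C{g^2}\sum_{1\le h<g/2}4^{-h}\|E_{g-h}\|+Cg^C4^{-g}.$$
Fix $\eta\in(0,1)$, and put
$$w_g=\max\big((4/5)^g,\eta\big),\qquad X=1+\sup_{g\ge2}\|E_g\|/w_g<\infty.$$
No constant below depends on $\eta$. Since $w_{g-h}\le(5/4)^hw_g$, we have $\epsilon_g\le CXw_g/g^2$. Iterating the first inequality of Lemma \ref{contr} gives
$$\alpha(E_g)\le CXw_g\sum_{i=3}^g\Big(\frac79\cdot\frac54\Big)^{g-i}\frac1{i^2}\le\frac{CXw_g}{g^2}.$$
Since $e(E_i)\to0$ and $w_i$ is nonincreasing, the second inequality gives
$$|e(E_g)|\le\sum_{i>g}\big(2\alpha(E_{i-1})+\epsilon_i\big)\le\frac{CXw_g}{g}.$$
By (\ref{osc}), $\|E_g\|\le C_1Xw_g/g$ with $C_1$ absolute. Separating the genera $g\ge2C_1$ from the finitely many others, we get $X\le X/2+C$. So $X$ is bounded independently of $\eta$. Let $\eta\to0$. \hfill$\Box$

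\medskip\noindent
{\bf Proof of Theorem \ref{main}.} Every $f\in\cR_g$ satisfies $f\ll4\pi\|f\|F_g^{(0)}$. By Lemma \ref{pos}, $\cV_nf\ll4\pi\|f\|V^{(0)}_{g,n}$ for all $n$. Take $f=F_g-F_g^{(0)}$, $f=F_g^{(k)}$ and $f=E_g$. Then (a), (b) and (c) follow from Proposition \ref{lead}, (\ref{Fk}) and Proposition \ref{exp}, respectively. \hfill$\Box$

\section{Closed formulas for surfaces of high genus}\label{Closed}

We now evaluate the leading term by the saddle point method. In both regimes, positivity reduces this to a local limit theorem.

\subsection{}
{\bf Arbitrary lengths.} The equation $\Phi'(z)=0$ reads
$$\chi\,\frac{zA_0'(z)}{A_0(z)}=\sum_{i=1}^nL_iz\coth(L_iz).$$
By (\ref{prod}), the left side decreases from $3\chi$ to $0$ on $(0,1/2]$. The right side is nondecreasing and starts at $n<3\chi$. So $\zeta$ is the unique solution in $(0,1/2]$.

\begin{lemm}\label{llt}
Let $\psi(z)$ be one of $1$, $4z^2$ and $2z/A_0(z)$. Uniformly in $n$ and $L$,
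$$[z^0]\,\psi\Phi=\frac{\psi(\zeta)\Phi(\zeta)}{\sqrt{2\pi}\,\sigma}\,\big(1+O(1/g)\big).$$
\end{lemm}
\noindent{\bf Proof.} Put $N=3g-3+n$ and $\varphi(x)=\Phi(\zeta e^{ix/2})/\Phi(\zeta)$. By (\ref{prod}) and the product formula for $\sinh$, $\varphi$ is the characteristic function of $X-N$, where $X$ is a sum of independent variables. Each summand is either Bernoulli, or geometric with ratio at most $1/4\rho_1^2<1$. The mean of $X$ is $N$, because $\Phi'(\zeta)=0$, and its variance is $\sigma^2$.

The variance of a geometric variable is at least its mean. With $y=L_i\zeta$, the $i$-th $\sinh$ factor contributes mean $\frac12(y\coth y-1)$ and variance $\frac14(y\coth y-y^2/\sinh^2y)$, which is at least half of that mean. Hence $\sigma^2\ge N/2$.

Consider a summand of variance $v$. Its characteristic function has modulus at most $e^{-cvx^2}$ for $|x|\le\pi$, with $c>0$ absolute. For $|x|\le1$, the third and fourth derivatives of its logarithm are $O(v)$. Therefore $|\varphi(x)|\le e^{-c\sigma^2x^2}$ on $[-\pi,\pi]$, and for $|x|\le\sigma^{-2/3}$,
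$$\varphi(x)=e^{-\sigma^2x^2/2}\big(1+\gamma x^3+O(\sigma^2x^4+\sigma^4x^6)\big),\qquad\gamma=O(\sigma^2).$$
By (\ref{prod}), $\psi(\zeta e^{ix/2})/\psi(\zeta)=1+\gamma'x+O(x^2)$ on $[-\pi,\pi]$, with $\gamma'=O(1)$. Insert these estimates in
$$[z^0]\,\psi\Phi=\frac{\Phi(\zeta)}{2\pi}\int_{-\pi}^\pi\psi(\zeta e^{ix/2})\,\varphi(x)\,dx.$$
The odd terms integrate to zero, and the rest gives a relative error $O(\sigma^{-2})=O(1/g)$. \hfill$\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{closed}.} By Proposition \ref{lead}, (\ref{Df}) and Lemma \ref{basic}(2),
$$W_g(\bd)-\frac{G_g(\bd)}{4\pi}\ll C\,\frac{1+n_0^2}{g}\,G_g(\bd).$$
Evaluating at $t^*$ and using ({\bf III}) proves (a). The main terms in (a) are nonnegative, so we may sum them in (\ref{br}):
$$V_{g,n}(L)=\Big(1+O\Big(\frac{1+n^2}{g}\Big)\Big)\frac{\Gamma(\chi)}{4\pi}\,[z^0]\,\Phi.$$
Lemma \ref{llt} with $\psi=1$ gives (b). In the same formula for $V_{g,n+1}(L,0)$, the function $\Gamma(\chi)\Phi$ is multiplied by $2\chi z/A_0$. For $V_{g-1,n+2}(L,0,0)$ it is multiplied by $4z^2$. So the other two cases of the lemma give (c). \hfill$\Box$

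\subsection{}
{\bf A positive density of boundary components.} Let all the $L_i$ be equal to $\ell\ge0$. Then (\ref{A}) is a function $A(z;s)$ of $z$ and of the single variable $s=s_1+\ldots+s_n$. The root $r$ satisfies
\begin{equation}\label{sr}
s=\frac{\sqrt{2r}\,J_1(2\pi\sqrt{2r})}{2\pi\,I_0(\ell\sqrt{2r})}.
\end{equation}
Let $s_c$ be the value of the right side at its first positive critical point. Consider the open set
$$\Omega=\{(z,s):\ z>0,\ 0<s<s_c,\ A(\,\cdot\,;s)>0\text{ on }(0,z]\}.$$

\begin{theo}\label{equal}
Fix $\ell\ge0$ and $K>1$. For $g/K\le n\le Kg$, as $g\to\infty$,
$$V_{g,n}(\ell,\ldots,\ell)=\big(1+O_{\ell,K}(1/g)\big)\,\frac{n!\,(2g-3)!}{8\pi^2\sqrt{\det\Sigma}}\ \min_{\Omega}\frac1{s^nA(z;s)^{2g-2}}.$$
Here the minimum is attained at a unique point, and $\Sigma$ is the Hessian of $(2-2g)\log A$ at that point in the variables $\log z^2$ and $\log s$.
\end{theo}
\noindent{\bf Proof.} Put $w=z^2$ and $U(w,s)=z^3/A(z;s)$. By (\ref{Vk}),
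$$V^{(0)}_{g,n}(\ell,\ldots,\ell)=\frac{n!\,(2g-3)!}{4\pi}\,[w^{3g-3}s^n]\,U^{2g-2}.$$
By Lemma \ref{pos}, applied to the coefficients of $ue^P$, the series $U$ has nonnegative coefficients. The coefficient of each $w^a$ is positive by (\ref{prod}). So is the coefficient of each $s^b$, because $D_0u=\frac{10}3u^2p_1$.

Next we find where the series converges. By (\ref{sr}), $r$ is analytic on $[0,s_c)$. On this interval $M_1>0$, and $M_1\to0$ as $s\to s_c$. By Pringsheim's theorem, each series $[w^a]U$ converges for $s<s_c$, while $U(0,s)=3/(2M_1)$ diverges at $s_c$. For $s<s_c$ the function $1/U$ is entire in $w$. A second use of Pringsheim's theorem shows that, for positive $z$ and $s$, the double series converges exactly on $\Omega$.

The function $(2g-2)\log U-(3g-3)\log w-n\log s$ is strictly convex and lower semicontinuous in $(\log w,\log s)$. It tends to infinity at infinity, since $(3/2,\,n/(2g-2))$ is interior to the convex hull of the support of $U$. So it has a unique minimum, which is a critical point because $\Omega$ is open. This point depends continuously on $n/(2g-2)$, and hence stays in a compact subset of $\Omega$.

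At this point the terms of $U$, divided by their sum, form a probability law on $\mathbb Z^2$ with exponential moments. It gives positive mass to $(0,0)$, $(1,0)$ and $(0,1)$. The sum of $2g-2$ independent samples has mean $(3g-3,n)$ and covariance $\Sigma$. By the Fourier argument of Lemma \ref{llt}, now in two variables, the sum equals its mean with probability $(1+O_{\ell,K}(1/g))/(2\pi\sqrt{\det\Sigma})$. This proves the formula for $V^{(0)}_{g,n}$, and Theorem \ref{main}(a) transfers it to $V_{g,n}$. \hfill$\Box$

\end{document}
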